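# Unconditional convergence to equilibrium for the BGK equation with large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-energy, finite-entropy solution of the nonlinear BGK equation on the torus, in up to three space dimensions, converges to the Maxwellian with the same mass, momentum and energy. No smallness, regularity or further a priori bound is assumed. Velocity moments propagate uniformly in time, and any moment of order above two gives a logarithmic rate. In one and two space dimensions the convergence is exponential for $L^p$ data with such a moment.

## 1. Introduction

Let $d\in\{1,2,3\}$, $x\in\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and $v\in\mathbb R^3$. Transport uses the first $d$ components of $v$. The BGK equation is
$$\partial_tf+v\cdot\nabla_xf=M_f-f,\qquad M_f=\rho\,\Gamma_{u,T}.$$
Here $\Gamma_{u,T}$ is the Gaussian density with mean $u$ and covariance $T\,\mathrm{Id}$, and $(\rho,\rho u,3\rho T)=\int f\,(1,v,|v-u|^2)\,dv$. Put $M=\Gamma_{0,1}$, $\langle v\rangle^2=1+|v|^2$, and
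$$\|g\|=\iint|g|\langle v\rangle^2,\qquad H(f)=\iint f\log\frac fM,\qquad E(t,x)=\int f\langle v\rangle^2dv .$$
Let $U_tg=g(x-tv,v)$ and $S_0(t)=e^{-t}U_t$. A *solution* is a function $f\ge0$, with $\|f_t\|$ and $H(f_t)$ locally bounded in $t$, such that
$$f_t=S_0(t-s)f_s+\int_s^tS_0(t-r)M_{f_r}\,dr\qquad(0\le s\le t).\tag{1.1}$$
By (1.1), solutions are continuous in $t$ for $\|\cdot\|$ and conserve total mass, momentum and energy. We assume $\iint f_0\,(1,v,|v|^2)=(1,0,3)$, so that $\int E\,dx=4$.

### Previous results

Global existence for data of finite energy and entropy goes back to Perthame [9]. Perthame and Pulvirenti [10] proved existence and uniqueness on the torus in a weighted $L^\infty$ class, with bounds that grow in time. The known long-time results are of three kinds.

* **Compactness.** The method of Desvillettes [3] gives convergence to Maxwellians along subsequences. It gives no rate. Without uniform control of the velocity tails, it does not identify the limiting temperature.
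* **Small data.** Exponential convergence holds near $M$ (Yun [12]; Achleitner, Arnold and Carlen [1]). It also holds for bounded data of large amplitude and small relative entropy (Bae, Ko, Lee and Yun [2]).
* **Conditional results.** For the Boltzmann equation, Desvillettes and Villani [4] obtained rates assuming uniform-in-time bounds on the solution; see also [6, 7]. For BGK the best result I know is due to Lee [8]. He proves exponential convergence on $\mathbb T^3$, in entropy and in weighted $L^\infty$, if $\langle v\rangle^\beta f_0\in L^\infty$ with $\beta>10$, $f_0\ge\varphi(v)$ for a nonzero $\varphi\geq0$, and the solution is *assumed* to satisfy $\sup_{t,x}\rho<\infty$.

To my knowledge, it has remained open whether a large solution must converge to $M$, even for smooth data.

### New results

**Theorem 1.** Let $d\le3$, and let $f$ be any solution with $H(f_0)\le H_0$.

(a) $\|f_t-M\|\to0$ as $t\to\infty$.

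(b) $\|f_t-M\|\le C(H_0)\,\|f_s-M\|$ for all $0\le s\le t$.

(c) If $\iint f_0\langle v\rangle^k<\infty$ for some $k>2$, then
$$\sup_{t\ge0}\iint f_t\langle v\rangle^k\le C,\qquad \|f_t-M\|\le C\,(\log(2+t))^{-(1-2/k)} ,$$
where $C$ depends only on $H_0$, $k$ and the initial moment.

**Theorem 2.** There is an absolute constant $\mu>0$ with the following property. Let $f$ be a solution with $f_0\in L^p$ for some $p>1$ and $\iint f_0\langle v\rangle^k<\infty$ for some $k>2$. Suppose that either

(i) $d\le2$, or

(ii) $d=3$ and $\sup_t\|E(t)\|_{L^{p_0}}<\infty$ for some $p_0>3/2$.

Then $\|f_t-M\|+H(f_t)\le C_f\,e^{-\mu t}$.

Theorem 1 and Theorem 2(i) are unconditional. For data as in [8], condition (ii) already follows from $\sup_t\|\rho(t)\|_{L^2}<\infty$. To see this, use $E\le\rho^{5/7}(\int f\langle v\rangle^7dv)^{2/7}$ and Theorem 1(c), which give $p_0=14/9$.

I do not prove unconditional *exponential* decay for $d=3$, and I do not claim that the logarithmic rate is optimal.

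### Method

We use the idea of Duong and Ottobre [5]. The splitting of a dynamics into conservative and dissipative parts can be read on densities, as an entropy (GENERIC) structure, or on observables, as a hypocoercive Kolmogorov equation. The chain rule for the conservative part connects the two readings. They apply this to diffusions and piecewise deterministic processes, including the Andersen thermostat. BGK is the nonlinear Andersen thermostat in which velocities are resampled from $M_f/\rho$.

We use this correspondence in two ways. First, by the chain rule, a linear $L^2$ hypocoercive estimate applies to a truncation of the entropy variable $\log f$ (Section 4). Lee [8] applies such an estimate to $\log f$ itself, under pointwise bounds on $f$. Second, we correct convex functionals of $f$ by a solution of the backward Kolmogorov equation stopped at the next collision (Section 5). This corrector is the main new ingredient. It controls cold, dense regions, which the conditional theory excludes by assumption.

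**Conventions.** We take $H_0\ge1$. Unless stated otherwise, constants depend only on $H_0$ and on the index $n$ of a weight, defined below. Pointwise statements hold almost everywhere. *Invariants* are the elements of $\mathrm{span}(1,v,|v|^2)$. We write
$$\theta=\min(1,T),\qquad\delta=\int f\log\frac f{M_f}\,dv,\qquad D(t)=\int\delta\,dx,\qquad h=\int|f-M|\langle v\rangle^2dv .$$

## 2. Preliminaries

**Lemma 2.1.** Let $\Psi(g)=\iint\beta(g,v)$, with $\beta\ge0$ convex in its first argument. If $\Psi(f_t)$ and $\Psi(M_{f_t})$ are locally bounded, then
$$\Psi(f_t)\le\Psi(f_s)+\int_s^t\big(\Psi(M_{f_r})-\Psi(f_r)\big)\,dr .$$

*Proof.* $\Psi$ is invariant under $U_t$. Jensen's inequality in (1.1) gives
$$\Psi(f_t)\le y(t):=e^{s-t}\Psi(f_s)+\int_s^te^{r-t}\Psi(M_{f_r})\,dr.$$
Then $y'=\Psi(M_f)-y\le\Psi(M_f)-\Psi(f)$. ∎

Since $H(f)-H(M_f)=D$, we obtain
$$H(f_t)+\int_0^tD\le H_0.\tag{2.1}$$

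**Lemma 2.2 (dispersion).** If $V\sim\Gamma_{u,T}$, the law of $x\pm rV$ on $\mathbb T^d$ has density at most $C\theta^{-d/2}(1+r^{-3})$. For $q\ge4$, functions $a\geq0$ and sets $A_r\subset\mathbb T^d$,
$$\mathbb E\,a(x+rV)\le C\theta^{-d/(2q)}(1+r^{-3/4})\|a\|_{L^q},\tag{2.2}$$
$$\int_0^\infty e^{-r}\,\mathbb P(x\pm rV\in A_r)\,dr\le C\Big(\theta^{-3/2}\int_0^\infty e^{-r}|A_r|\,dr\Big)^{1/4}.\tag{2.3}$$

*Proof.* The periodization of a one-dimensional Gaussian density is at most one plus its maximum. This gives the density bound, and Hölder's inequality gives (2.2).

Let $Z$ be the expression in parentheses in (2.3). Splitting at $r=\eta\le1$ bounds the left side by $\eta+C\eta^{-3}Z$. Take $\eta=Z^{1/4}$ if $Z\le1$. Otherwise the claim is trivial. ∎

A weight $\phi(v)=\Phi(\langle v\rangle^2)$ is *admissible of index $n\ge1$* if $\Phi$ is $C^1$ and piecewise $C^2$ on $[1,\infty)$, and
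$$1\le\Phi(1)\le2,\qquad\Phi'\ge1,\qquad z\Phi'\le n\Phi,\qquad0\le z^2\Phi''\le n^2\Phi .$$
For example, $\langle v\rangle^k$ is admissible for $k\ge2$. Put $E_\phi=\int f\phi\,dv$ and $\tilde E_\phi=\int M_f\phi\,dv$.

**Lemma 2.3.** For admissible $\phi$,
$$\tilde E_\phi\le(1+C_n\theta)E_\phi,\qquad M_f\phi\le C_n\tilde E_\phi\,\Gamma_{u,2T},\qquad\iint f_t\phi\le e^{C_nt}\iint f_0\phi .$$

*Proof.* Let $z=E/\rho=1+|u|^2+3T$. By Jensen's inequality, $E_\phi$ and $\tilde E_\phi$ are both at least $\rho\Phi(z)$.

Let $W$ be a standard Gaussian vector and $\zeta=\langle u+\sqrt T\,W\rangle^2$. Then
$$\mathbb E\zeta=z,\qquad\zeta\le2z(1+|W|^2),\qquad|\zeta-z|\le C\sqrt{Tz}\,(1+|W|^2).$$
The bound $\Phi(\zeta)\le\Phi(z)\max(1,\zeta/z)^n$ gives the second claim. Moreover,
$$\Phi(\zeta)-\Phi(z)-\Phi'(z)(\zeta-z)\le C\Phi(z)(\zeta/z-1)^2(1+\zeta/z)^n .$$
For $\zeta\ge z/2$ this is Taylor's formula, and for $\zeta<z/2$ the left side is at most $n\Phi(z)$. Taking expectations and using $T/z\le\theta$ gives the first claim.

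For the last claim, replace $\Phi$ beyond $R$ by its tangent line at $R$. The new weight is admissible with the same index and has quadratic growth. Apply (1.1) and Gronwall's lemma, and let $R\to\infty$. ∎

The next lemma says that every point receives a fixed amount of gas with spread-out velocities. Let $Q=[-\frac12,\frac12]^3$.

**Lemma 2.4.** There is $c_0\in(0,1]$ such that, for $t\ge2$,
$$\rho\ge c_0,\qquad\rho T\ge c_0,\qquad\frac{1+|u|^2}T+\log_+T\le C(1+\delta+\log_+\rho).\tag{2.4}$$
Consequently, for all $\tau>0$,
$$|\{x:T<\tau\}|\le C\tau\min\Big(\int_{\{T<\tau\}}\rho\,dx,\ D(t)+\tau\Big).\tag{2.5}$$

*Proof.* Let $\Xi=|\log\rho|+\frac12|u|^2+\frac32(T-1-\log T)$. From $H(M_f)\le H_0$ we get
$$\int\rho\,\Xi\,dx\le H_0+1.\tag{2.6}$$
So at each time $s$ the set $A_s=\{\Xi\le2H_0+2\}$ carries at least half of the mass. On this set $(\rho,u,T)$ lies in a fixed compact set. Hence $|A_s|\ge c$, and $M_f\ge c_1$ on $A_s\times Q$ for some $c_1\in(0,1]$.

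Fix $(t,x)$ with $t\ge2$. By (1.1),
$$f(t,x,v)\ge b(v):=c_1\mathbf 1_Q(v)\int_1^2e^{-r}\mathbf 1_{A_{t-r}}(x-rv)\,dr .$$
For $1\le r\le2$ we have $\int_Q\mathbf 1_A(x-rv)\,dv\ge|A|/8$. Thus $0\le b\le\mathbf 1_Q$ and $b_0:=\int b\ge c$. These facts imply $\int b|v-u|^2dv\ge c(1+|u|^2)$, and the first two bounds in (2.4) follow.

For $y\ge b\ge0$ and $m>0$ we have $y\log(y/m)-y+m\ge b\log(b/m)-b$. Indeed, the left side is nonnegative and is increasing in $y\ge m$. Therefore
$$\delta\ge-1-b_0\log\rho+\tfrac32b_0\log(2\pi T)+c\,\frac{1+|u|^2}T .$$
Absorbing the negative part of $\log T$ into the last term completes (2.4).

The first bound in (2.5) follows from $\rho T\ge c_0$. For the second we may assume that $\tau$ is small. Then $T<\tau$ forces $\delta\ge c/\tau$ or $\rho\ge e^{c/\tau}$, and Markov's inequality applies. ∎

By (2.4), the condition $E\le K$ confines $(\rho,u,T)$ to a compact set when $t\geq2$. So for each $K$ we can fix $\Lambda_0\ge1$ and $\Lambda_1\in[\frac14,\frac12)$ such that
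$$M_f\le G_K:=Me^{\Lambda_0+\Lambda_1|v|^2}\qquad\text{where }E\le K,\ t\ge2.\tag{2.7}$$

## 3. Linear estimates

The results of this section are of a known type, and we include short proofs. The first is an observability estimate as in [11, 8]. The second uses the factorization method of [6].

**Lemma 3.1.** Let $\nu$ be $\mathbf 1_Q\,dv$ or $M\,dv$, and let $P$ be the orthogonal projection of $L^2(\nu)$ onto the invariants. There is an absolute $t_0\ge1$ such that, in $L^2(dx\,d\nu)$,
$$\Big\|\psi-P\!\int\psi\,dx\Big\|_2^2\le\frac2{t_0}\int_0^{t_0}\|(1-P)U_t\psi\|_2^2\,dt .$$

*Proof.* Expand in Fourier series in $x$. The zero mode is immediate. On a mode $j\ne0$, $U_t$ is multiplication by $e^{-2\pi itj\cdot v}$.

Let $(e_a)$ be an orthonormal basis of the invariants. The densities $e_ae_b\nu$ have bounded variation, so $|\langle e_a,U_te_b\rangle|\le C/(1+|t|)$ uniformly in $j\neq0$. The operator $A=t_0^{-1}\int_0^{t_0}U_t^*PU_t\,dt$ therefore satisfies
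$$\|A\|_{HS}^2=t_0^{-2}\int_0^{t_0}\!\!\int_0^{t_0}\sum_{a,b}|\langle e_a,U_{t-s}e_b\rangle|^2\,ds\,dt\le C/t_0 .$$
Choose $t_0$ so that $1-A\ge\frac12$. This is the claim on the mode $j$. ∎

Let $\Pi g=MP(g/M)$, with $\nu=M\,dv$. This projection is bounded for $\|\cdot\|$. Let $S(t)$ be the semigroup generated by $-v\cdot\nabla_x+\Pi-1$.

**Lemma 3.2.** There are absolute constants $\lambda\in(0,\frac14]$ and $C$ such that $\|S(t)g\|\le Ce^{-\lambda t}\|g\|$ whenever $\iint g\,(1,v,|v|^2)=0$.

*Proof.* First work in $\mathcal H=L^2(M^{-1}dx\,dv)$, and write $g_t=S(t)g$. We have $\|g_t-U_tg\|_{\mathcal H}\le\int_0^t\|(1-\Pi)g_r\|_{\mathcal H}\,dr$. Lemma 3.1 then gives
$$\|g\|_{\mathcal H}^2\le C\int_0^{t_0}\|(1-\Pi)g_t\|_{\mathcal H}^2\,dt=\tfrac C2\big(\|g\|_{\mathcal H}^2-\|g_{t_0}\|_{\mathcal H}^2\big).$$
This proves exponential decay in $\mathcal H$.

Put $\mathcal K=\Pi S_0$, and let $*$ denote convolution in time. Duhamel's formula gives
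$$S=S_0+S_0*\mathcal K+S_0*\mathcal K^{*2}+S*\mathcal K^{*3},\qquad\mathcal K^{*3}=(\Pi S_0\Pi)*(\Pi S_0\Pi)*\mathcal K .$$
On the range of $\Pi$, the operator $\Pi S_0(r)\Pi$ is a $5\times5$ matrix of convolutions in $x$. By Lemma 2.2, its kernels have $L^{4/3}$ norm at most $Ce^{-r}(1+r^{-3/4})$. They map $L^1$ to $L^{4/3}$ and $L^{4/3}$ to $L^2$. Hence $\|\mathcal K^{*3}(t)g\|_{\mathcal H}\le Ce^{-t/2}\|g\|$.

All these operators preserve the moment condition, and $\|\cdot\|\le C\|\cdot\|_{\mathcal H}$. The claim follows. ∎

The map from the five moments of $f$ to $M_f$ is smooth near the moments of $M$, and its linearization there is $\Pi$. Use Taylor's formula when $h$ is small, and $E\le4+h\le Ch$ otherwise. This gives
$$|M_f-M|\langle v\rangle^2\le Ch\,(\Gamma_{u,2T}+\Gamma_{0,4}),\tag{3.1}$$
and also $\int|M_f-M-\Pi(f-M)|\langle v\rangle^2dv\le C\min(h,h^2)$. The remainder $M_f-M-\Pi(f-M)$ has zero mass, momentum and energy. So Lemma 3.2 yields
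$$\|f_t-M\|\le Ce^{-\lambda(t-s)}\|f_s-M\|+C\int_s^te^{-\lambda(t-r)}\int\min(h,h^2)\,dx\,dr .\tag{3.2}$$

## 4. Intervals of small dissipation

**Lemma 4.1.** There are $\alpha,\Delta_0>0$ and a compact set $\mathcal C\subset(0,\infty)\times\mathbb R^3\times(0,\infty)$ with the following property. Let $I=[s,s+t_0]$ with $s\ge2$, and suppose $\int_ID\le\Delta$ with $0<\Delta\le\Delta_0$. Then there are a point $(\rho_*,u_*,T_*)\in\mathcal C$ and a set $\Sigma\subset I\times\mathbb T^d$ with $|\Sigma|\le C\Delta^\alpha$ such that, off $\Sigma$,
$$(\rho,u,T)\in\mathcal C,\qquad|(\rho,u,T)-(\rho_*,u_*,T_*)|\le C\Delta^\alpha .$$

*Proof.* Let $R=\Delta^{-\gamma}$, with $\gamma$ chosen below, and let $\Omega=\{\rho\le R,\ \delta\le1\}\subset I\times\mathbb T^d$. Then $|\Omega^c|\le t_0/R+\Delta$. By (2.4), there is $C_1\geq1$ such that
$$|\log M_f|\le L:=C_1(1+\log R)\quad\text{on }\Omega\times Q.$$

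Let $\ell(z)=\max(-L,\min(L,\log z))$. It satisfies $|\ell(y)-\ell(z)|^2\le2Le^L|y-z|$. Put $\psi=\ell(f_s)$ and $\xi=\mathbf 1_\Omega\log M_f$.

Pinsker's inequality gives $\int_I\|f-M_f\|_{L^1}dt\le C\sqrt\Delta$. The equation then gives $\|f_t-U_{t-s}f_s\|_{L^1}\le C\sqrt\Delta$ on $I$. Since $U_t$ commutes with composition by $\ell$,
$$\int_I\|U_{t-s}\psi-\xi_t\|_{L^2(\mathbb T^d\times Q)}^2\,dt\le CLe^L\sqrt\Delta+L^2|\Omega^c|\le C\Delta^{3\alpha},$$
where we choose $\gamma=1/(4C_1)$ and $\alpha=\gamma/4$.

Since $(1-P)\xi=0$, Lemma 3.1 provides an invariant $\xi_*(v)$, independent of $(t,x)$, with $\|\psi-\xi_*\|_2^2\le C\Delta^{3\alpha}$. Hence $\int_I\|\xi_t-\xi_*\|_2^2\,dt\le C\Delta^{3\alpha}$. Define
$$\Sigma=\Omega^c\cup\{(t,x):\|\xi-\xi_*\|_{L^2(Q)}>\Delta^\alpha\}.$$
Then $|\Sigma|\le C\Delta^\alpha$.

The set $\{\rho\le2\}$ has measure at least $t_0/2$, so it meets $\Sigma^c$ when $\Delta_0$ is small. At such a point, (2.4) confines $(\rho,u,T)$ to a fixed compact set. Finally, $(\rho,u,T)\mapsto\log(\rho\Gamma_{u,T})$ is a diffeomorphism onto an open subset of the invariants. For small $\Delta_0$, this gives all the claims. ∎

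Fix $K_0\ge8$ such that $\rho(1+|u|^2+3T)\le K_0$ on $\mathcal C$, and put $F_t=\{x:E(t,x)>K_0\}$. For an interval $J\subset[2,\infty)$, define
$$\bar g(t)=\int_Je^{-|t-r|}g(r)\,dr,\qquad N_\varepsilon=\{t\in J:\overline{|F|}(t)>\varepsilon\}.$$
Note that $\int_{\mathbb R}\bar g=2\int_Jg$.

**Corollary 4.2.** $|N_\varepsilon|\le C(\varepsilon,H_0)$, uniformly in $J$.

*Proof.* Divide $[2,\infty)$ into intervals of length $t_0$. Let $W$ be the union of those on which $\int D>\Delta$. By (2.1), $|W|\le t_0H_0/\Delta$. Applying Lemma 4.1 on the other intervals gives $\overline{|F|}\le C\Delta^\alpha+\overline{\mathbf 1_W}$. Choose $\Delta\le\Delta_0$ with $C\Delta^\alpha\le\varepsilon/2$. Then $|N_\varepsilon|\le4|W|/\varepsilon$. ∎

## 5. The backward corrector

Fix
$$K=\max(K_0,\,4\|G_{K_0}\|+20),\qquad G=G_K,\qquad\tau_0=c_0/K,$$
and put
$$B_t=\{x:E>K\}\subset F_t,\qquad m(t)=\int_{B_t}\rho\,dx,\qquad\sigma=\min(1,T/\tau_0).$$
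Since $\tau_0\le1$ and $\rho T\ge c_0$, for $t\ge2$ we have
$$\theta\le\sigma,\qquad\{T<\tau_0\}\subset B_t,\qquad\sigma E\ge K\ \text{ on }B_t.\tag{5.1}$$

Given $J\subset[2,\infty)$, define
$$a(t,x)=(2-\sigma)\mathbf 1_{B_t}(x)\mathbf 1_J(t),\qquad w(t,x,v)=\int_0^\infty e^{-r}a(t+r,x+rv)\,dr.\tag{5.2}$$
Thus $w\in[0,2]$ is the expected value of $a$ at the next collision. Colder points have larger $a$. We will see that a particle emitted from a cold point tends to collide next at a much warmer one, unless the temperature is small compared with the dissipation.

Along almost every characteristic, $f$ and $w$ are absolutely continuous, with $f'=M_f-f$ and $w'=w-a$. Let $\phi$ be admissible with $\iint f_0\phi<\infty$, and put $X(t)=\iint f_t\phi w_t$. Then
$$X(t)-X(s)=\int_s^t\!\!\int\Big(\int M_f\phi w\,dv-aE_\phi\Big)dx\,dr .\tag{5.3}$$
All terms are finite by Lemma 2.3.

**Lemma 5.1.** There is $\varepsilon_n>0$, independent of $J$, such that for $\varepsilon\le\varepsilon_n$, $t\in J$ and $x\in B_t$,
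$$\int M_f\phi w\,dv-aE_\phi\le\Big(-\frac\sigma2+C\,\bar m(t)\bar D(t)+C\mathbf 1_{N_\varepsilon}(t)\Big)E_\phi .$$

*Proof.* Fix $(t,x)$. The symbols $T,\theta,\sigma$ denote the values at this point. Let $R$ be a standard exponential variable, and let $V$ be independent of $R$ with density $M_f\phi/\tilde E_\phi$. Put $\hat w=\mathbb E\,a(t+R,x+RV)\le2$. By Lemma 2.3, it suffices to prove
$$(1+C_n\theta)\hat w\le2-\tfrac32\sigma+C\bar m\bar D+C\mathbf 1_{N_\varepsilon}.\tag{5.4}$$
This is trivial on $N_\varepsilon$, so let $t\notin N_\varepsilon$. By Lemma 2.3 and (2.3), every family of sets $A_r$ satisfies
$$\mathbb P\big(t+R\in J,\ x+RV\in A_{t+R}\big)\le C\big(\theta^{-3/2}\,\overline{|A|}(t)\big)^{1/4}.\tag{5.5}$$

Let $\kappa=4C_n+3$. Suppose for the moment that $\kappa T\le\tau_0$, and take $A_r=\{y:T(r,y)<\kappa T\}\subset B_r$. By (2.5),
$$\overline{|A|}\le CT\big(\min(\bar m,\bar D)+T\big)\le CT\big(\sqrt{\bar m\bar D}+T\big).$$
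So the probability in (5.5) is at most $C\big(\sqrt{\bar m\bar D/T}+\sqrt T\big)^{1/4}$. Fix $C_*$ large and $\tau_1\in(0,\tau_0/\kappa]$ small, so that this is at most $\frac12$ whenever $C_*\bar m\bar D\le T\le\tau_1$.

*Case 1: $C_*\bar m\bar D\le T\le\tau_1$.* Outside the event just considered, $a(t+R,x+RV)\le2-\kappa\sigma$. Hence $\hat w\le2-\kappa\sigma/2$, and
$$(1+C_n\theta)\hat w\le2-\kappa\sigma/2+2C_n\sigma=2-\tfrac32\sigma .$$

*Case 2: $T<C_*\bar m\bar D$.* Then $\theta\le\sigma\le C\bar m\bar D$, and (5.4) follows from $\hat w\le2$.

*Case 3: $T>\tau_1$.* Apply (5.5) with $A_r=B_r\subset F_r$. This gives $\hat w\le C(\tau_1^{-3/2}\varepsilon)^{1/4}$. If $\varepsilon_n$ is small, then $(1+C_n)\hat w\le\frac12\le2-\frac32\sigma$. ∎

**Proposition 5.2.** There is $\varepsilon_*>0$ such that, for every $J=[s,s']\subset[2,\infty)$,
$$\int_J|B_t|\,dt\le2\|f_s-M\|+C\sup_{t\in J}\Big(\int_{B_t}E\,dx\Big)^2+C|N_{\varepsilon_*}|.\tag{5.6}$$
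In particular, $\int_2^\infty|B_t|\,dt\le C$.

*Proof.* Take $\phi=\langle v\rangle^2$ and $\varepsilon_*\le\varepsilon_1$, and write $\mathcal B=\int_J|B_t|\,dt$. We have $X(s')=0$, and
$$X(s)\le2\|f_s-M\|+\iint M\phi w_s\le2\|f_s-M\|+8\mathcal B .$$

We now estimate the right side of (5.3) over $J$. By Lemma 5.1, (5.1) and $\int\bar D\le2H_0$, the points $x\in B_t$ contribute at most
$$-\tfrac K2\mathcal B+C\sup_J\Big(\int_{B_t}E\Big)^2+C|N_{\varepsilon_*}|.$$

Off $B_t$ we have $a=0$ and, by (2.7), $M_f\le G_{K_0}+G\mathbf 1_{F_t}$. The term $G_{K_0}$ contributes at most $2\|G_{K_0}\|\mathcal B$. After a change of variables, the other term contributes at most
$$\int_J\!\int a(t,y)\int_0^\infty\! e^{-r}\,\mathbf 1_J(t-r)\int G\phi\,\mathbf 1_{F_{t-r}}(y-rv)\,dv\,dr\,dy\,dt\le C\int_J|B_t|\,\overline{|F|}(t)^{1/4}dt .$$
Here we bounded $G\phi$ by a multiple of a fixed Gaussian and used (2.3). For small $\varepsilon_*$, the last expression is at most $\mathcal B+C|N_{\varepsilon_*}|$.

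Since $K/2\ge2\|G_{K_0}\|+10$, adding these estimates gives (5.6). The final claim follows from $\int E\,dx=4$ and Corollary 4.2. ∎

**Proposition 5.3 (uniform moments).** For every admissible $\phi$,
$$\sup_{t\ge0}\iint f_t\phi\le C\iint f_0\phi.$$

*Proof.* Lemma 2.3 covers $t\le2$. Take $J=[2,\infty)$, and apply Lemma 2.1 to $Z(t)=\iint(f_t-G)_+\phi$.

Off $B_t$ we have $(M_f-G)_+=0$. On $B_t$ we use $(M_f-G)_+-(f-G)_+\le M_f-f+G$, together with Lemma 2.3 and $\theta\le\sigma$. This gives
$$Z(t)\le Z(2)+\int_2^t\Big(C_n\int_{B_r}\sigma E_\phi\,dx+C|B_r|\Big)dr .$$

In (5.3), the points off $B_r$ contribute at most $\iint G\phi w_r\le C\overline{|B|}(r)$ at time $r$. The points of $B_r$ are covered by Lemma 5.1. For $Y=Z+2C_nX$, the terms containing $\sigma$ cancel, and
$$Y(t)\le Y(2)+C\int_2^t\big(|B_r|+\overline{|B|}\big)\,dr+C\int_2^t\big(\bar D+\mathbf 1_{N_{\varepsilon_n}}\big)\iint f_r\phi\;dr .$$
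Moreover $\iint f_r\phi\le Y(r)+C$. The functions $|B|$, $\overline{|B|}$, $\bar D$ and $\mathbf 1_{N_{\varepsilon_n}}$ all have integral at most $C$ over $[2,\infty)$. Gronwall's lemma concludes the proof. ∎

## 6. Proof of Theorem 1

### Stability

Write $\Lambda=\log(G/M)=\Lambda_0+\Lambda_1|v|^2$. We truncate the entropy variable at this invariant:
$$\beta(z,v)=\int_{M}^z\min\big(\log(y/M),\Lambda\big)\,dy,\qquad\mathcal L(t)=\iint\beta(f_t,v).$$
The function $\beta$ is convex in $z$ and satisfies $0\le\beta\le\Lambda|z-M|$. In particular, $\mathcal L$ is continuous in $t$.

The tangent line at $z=Me^\xi$ gives
$$\beta(z,v)\ge\xi z-M(e^\xi-1)\qquad\text{for every }\xi\le\Lambda.\tag{6.1}$$
Take $\xi=\eta\langle v\rangle^2\,\mathrm{sgn}(f-M)$ with $0<\eta\le\frac14$. This yields $\int\beta(f,v)\,dv\ge\eta h-C\eta^2$. Optimizing in $\eta$, we obtain
$$c\int\min(h,h^2)\,dx\le\mathcal L(t)\le C\|f_t-M\|.\tag{6.2}$$
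On $F_t$ we have $h\ge E-4\ge E/2\ge4$. Therefore
$$8|F_t|\le\int_{F_t}E\,dx\le C\mathcal L(t).\tag{6.3}$$

Let $t\ge2$. Off $B_t$, the derivative $\partial_z\beta(M_f,v)=\log(M_f/M)$ is an invariant, so convexity gives $\int\beta(M_f,v)\,dv\le\int\beta(f,v)\,dv$.

On $B_t$ we use $\Lambda z-G+M\le\beta(z,v)\le\Lambda z+M$. The lower bound is (6.1), and the upper bound follows from $\beta(0,v)=M$ and $\partial_z\beta\le\Lambda$. Since $\Lambda$ is an invariant, $\int(\beta(M_f,v)-\beta(f,v))\,dv\le\int G\,dv$. Lemma 2.1 now gives
$$\mathcal L(t)\le\mathcal L(s)+C\int_s^t|B_r|\,dr\qquad(2\le s\le t).\tag{6.4}$$

Let $J=[s,s']$ and $\mathcal L^*=\sup_J\mathcal L$. If $\mathcal L^*$ is below a small constant, then $N_{\varepsilon_*}$ is empty by (6.3). In that case (5.6) and (6.2)–(6.4) give
$$\mathcal L^*\le C\|f_s-M\|+C(\mathcal L^*)^2 .$$
If $\|f_s-M\|$ is small enough, continuity in $s'$ yields $\mathcal L(t)\le C\|f_s-M\|$ for all $t\ge s$. Inserting this and (6.2) into (3.2) proves (b) in this case.

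If $\|f_s-M\|$ is not small, (b) follows from $\|f_t-M\|\le8$. Finally, (3.2) and Gronwall's lemma cover the interval $[0,2]$. This proves (b).

### Convergence and rate

Define
$$\omega(z)=\inf_{R\ge1}\Big(R^2z+\sup_{t\ge0}\iint_{\langle v\rangle>R}f_t\langle v\rangle^2\Big).$$
This function is concave and increasing, and $\omega(z)\ge z$. If $0\le g\le f_t$, then $\|g\|\le\omega(\|g\|_{L^1})$.

Under the hypothesis of (c), Proposition 5.3 gives the moment bound. Hence $\omega(z)\le Cz^{1-2/k}$ for $z\le1$.

In general, choose $R_j\ge2^j$ with $\iint f_0\langle v\rangle^4/(\langle v\rangle^2+R_j)\le2^{-j}$, and set
$$\Phi(z)=z+\sum_{j\ge1}\frac{z^2}{z+R_j}.$$
This defines an admissible weight of index $2$, with $\iint f_0\phi<\infty$ and $\Phi(z)/z\to\infty$. Proposition 5.3 then shows that $\omega(0+)=0$.

It therefore suffices to prove, for large $t$,
$$\|f_t-M\|\le C\omega_t,\qquad\omega_t:=\omega(1/\log t).\tag{6.5}$$

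By (2.1), some interval $I\subset[2,t]$ of length $t_0$ has $\int_ID\le\Delta:=2t_0H_0/t$. Apply Lemma 4.1, and let $M_*=\rho_*\Gamma_{u_*,T_*}$. Choose $s\in I$ with $D(s)\le C\Delta$ and $|\Sigma_s|\le C\Delta^\alpha$, where $\Sigma_s$ is the slice of $\Sigma$ at time $s$.

Splitting at $\rho=\Delta^{-\alpha/2}$ and using (2.6), we get $\int_{\Sigma_s}\rho\le C/\log t$. Hence $\int_{\Sigma_s}E\le C\omega_t$. Together with Lemma 4.1 off $\Sigma_s$, this gives
$$\|M_{f_s}-M_*\|\le C\omega_t.$$
By the conservation laws, the moments of $M_*$ are within $C\omega_t$ of $(1,0,3)$. Its parameters lie in $\mathcal C$, so $\|M_*-M\|\le C\omega_t$.

Finally, $\|f_s\|=\|M_{f_s}\|$, so Pinsker's inequality gives
$$\|f_s-M_{f_s}\|=2\|(f_s-M_{f_s})_+\|\le2\omega(C\sqrt\Delta)\le C\omega_t .$$
Thus $\|f_s-M\|\le C\omega_t$, and (b) gives (6.5). This proves (a) and (c). ∎

## 7. Proof of Theorem 2

We may assume $p\le2$. In this section constants may also depend on $p$, $k$ and $f_0$.

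**Step 1: integrability on bounded time intervals.** Let $\beta_R(z)=\int_0^z\min(y,R)^{p-1}dy$. This function is convex and comparable to $z\min(z,R)^{p-1}$.

At each point, half of the mass of $f$ lies in the ball $|v-u|^2\le6T$. So a quarter of the mass lies where $f\ge c\sup_vM_f$. It follows that $\int\beta_R(M_f)\,dv\le C\int\beta_R(f)\,dv$, uniformly in $R$. Lemma 2.1 and Gronwall's lemma give
$$\|f_t\|_{L^p}\le Ce^{Ct}.\tag{7.1}$$

Choose $\vartheta\in(0,1)$ so small that $j=(k(1-\vartheta)-2)/\vartheta>3$, and define $p_1>1$ by $1/p_1=1-\vartheta+\vartheta/p$. By interpolation and Hölder's inequality,
$$\int\langle v\rangle^2\|f_t\|_{L_x^{p_1}}dv\le\Big(\iint f_t\langle v\rangle^k\Big)^{1-\vartheta}\Big(\int\langle v\rangle^{-j}\|f_t\|_{L^p_x}dv\Big)^{\vartheta}\le Ce^{Ct}.\tag{7.2}$$
In particular, $\|h_t\|_{L^{p_1}}$ is locally bounded in $t$.

**Step 2: exponential decay in norm.** Let $p_*=\max(1,d/2)$. Then $\|h_t\|_{L^{p_*}}\to0$. In case (i) this is Theorem 1(a). In case (ii) it follows from Theorem 1(a) by interpolation, since $h\le E+4$.

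Fix $q\ge4$ so large that $q/(q-1)\le p_1$ and that $\gamma=p_*/q$ satisfies $1+\gamma\le p_1$. Given $\varepsilon\in(0,1)$, choose $s\ge2$ such that $\|h_t^\gamma\|_{L^q}\le\varepsilon$ for all $t\ge s$. For $s'>s$, put
$$\mathcal I_\gamma=\int_s^{s'}e^{\lambda(t-s)/2}\int h^{1+\gamma}dx\,dt,\qquad\mathcal I_0=\int_s^{s'}e^{\lambda(t-s)/2}\|f_t-M\|\,dt .$$
Both are finite by Step 1. Since $\min(h,h^2)\le h^{1+\gamma}$, (3.2) gives
$$\mathcal I_0\le C+C\mathcal I_\gamma.\tag{7.3}$$

Now define $w$ as in (5.2), but with $a=\mathbf 1_{[s,s']}(t)\,e^{\lambda(t-s)/2}h^\gamma$. Subtract $M$ in (1.1), take absolute values, and integrate against $a\langle v\rangle^2$. We obtain
$$\mathcal I_\gamma\le\iint|f_s-M|\langle v\rangle^2w_s+\int_s^{s'}\!\!\iint|M_f-M|\langle v\rangle^2w\;dt .$$
We have $\sup_v\|w_s\|_{L^q_x}\le2\varepsilon$. So, by (7.2), the first term is at most a constant $C_s$ independent of $s'$.

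By (2.4), $\theta^{-1}\le C\rho\le C(1+h)$. Also $d/(2q)\le\gamma$. Thus (3.1) and (2.2) give
$$\int|M_f-M|\langle v\rangle^2w\,dv\le C\varepsilon\,e^{\lambda(t-s)/2}\,h(1+h)^\gamma .$$
Therefore
$$\mathcal I_\gamma\le C_s+C\varepsilon(\mathcal I_0+\mathcal I_\gamma).$$
Here and in (7.3), $C$ is independent of $s$, $s'$ and $\varepsilon$. For small $\varepsilon$, the two inequalities bound $\mathcal I_\gamma$ uniformly in $s'$. Then (3.2) gives
$$\|f_t-M\|\le C_fe^{-\lambda t/2}.$$

**Step 3: entropy.** We have the pointwise bound
$$f\log(f/M)-f+M\le|f-M|\big(C\langle v\rangle^2+\log_+f\big).$$
Splitting at $f=e^A$, with $A\ge1$, we find
$$H(f_t)\le(C+A)\|f_t-M\|+Ce^{-(p-1)A/2}\|f_t\|_{L^p}^p .$$
Take $A$ to be a large multiple of $1+t$ and use (7.1). This gives $H(f_t)\le C_f(1+t)e^{-\lambda t/2}$, and Theorem 2 follows with $\mu=\lambda/4$. ∎

## References

1. F. Achleitner, A. Arnold, E. A. Carlen, *On multi-dimensional hypocoercive BGK models*, arXiv:1711.07360.
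2. G.-C. Bae, G. Ko, D. Lee, S.-B. Yun, *Large amplitude problem of BGK model: relaxation to quadratic nonlinearity*, arXiv:2301.09857.
3. L. Desvillettes, *Convergence to equilibrium in large time for Boltzmann and B.G.K. equations*, Arch. Rational Mech. Anal. 110 (1990).
4. L. Desvillettes, C. Villani, *On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation*, Invent. Math. 159 (2005), 245–316.
5. M. H. Duong, M. Ottobre, *Non-reversible processes: GENERIC, hypocoercivity and fluctuations*, arXiv preprint, November 2021.
6. M. P. Gualdani, S. Mischler, C. Mouhot, *Factorization of non-symmetric operators and exponential H-theorem*, Mém. Soc. Math. Fr. 153 (2017).
7. L. He, J.-C. Jiang, J.-I. Kim, D. Lee, S. Park, *A kinetic concentration criterion for large-data Boltzmann dynamics*, arXiv:2610.12093.
8. D. Lee, *Constructive trend to equilibrium for low-regularity Boltzmann and BGK equations*, arXiv:2611.23902.
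9. B. Perthame, *Global existence to the BGK model of Boltzmann equation*, J. Differential Equations 82 (1989), 191–205.
10. B. Perthame, M. Pulvirenti, *Weighted $L^\infty$ bounds and uniqueness for the Boltzmann BGK model*, Arch. Rational Mech. Anal. 125 (1993).
11. M.-B. Tran, *Convergence to equilibrium of some kinetic models*, J. Differential Equations 255 (2013).
12. S.-B. Yun, *Cauchy problem for the Boltzmann-BGK model near a global Maxwellian*, arXiv:1009.5570.
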